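\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Q}{\mathbb{T}^d}
\newcommand{\vr}{\varrho}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vv}{\vc{v}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RS}{\mathbb{R}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\Div}{{\rm div}_x}
\newcommand{\Grad}{\nabla_x}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\dist}{{\rm dist}}
\newcommand{\D}{\,{\rm d}}
\newcommand{\intO}[1]{\int_{\Q} #1 \D x}
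\newcommand{\ep}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\link}[2]{\xrightarrow{\;#1,\ #2\;}}

\title{Admissible weak solutions to the isentropic Euler system\\ beyond the monatomic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the isentropic Euler system on the torus has a global weak solution satisfying the total energy inequality for all initial data of finite energy, vacuum included. The result holds for $1<\gamma<3$ in three dimensions and for $1<\gamma<(5+\sqrt{13})/2\approx 4.3$ in two dimensions. The main difficulty is the range $\gamma>1+2/d$, where convex integration applied to an average of two solutions produces more energy than the two solutions carry. We reduce the excess by thin layers of near vacuum, and we compensate for the rest by adjusting the weights of the average in time. For every $\gamma>1$, we also obtain solutions whose energy exceeds its initial value by an arbitrarily flat function of time.
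\end{abstract}

\tableofcontents

\section{Introduction}

A fundamental result of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2} says that a strict subsolution of the incompressible Euler equations can be turned into infinitely many weak solutions by adding fast oscillations. Wiedemann \cite{W} deduced global existence for all data of finite energy, with an energy that jumps upwards at the initial time. Solutions without such a jump were found for a dense set of data by Sz\'ekelyhidi and Wiedemann \cite{SW}, and very recently for all data by Demmel and Wiedemann \cite{DW}. We study the corresponding question for the isentropic Euler system
\begin{equation}\label{E}
\partial_t\vr+\Div\vm=0,\qquad
\partial_t\vm+\Div\left(\frac{\vm\otimes\vm}{\vr}\right)+\Grad p(\vr)=0,\qquad p(\vr)=a\vr^\gamma,
\end{equation}
where $a>0$, $\gamma>1$, on the torus $\Q=R^d/Z^d$, $d=2,3$.

\subsection{Admissible solutions and the adiabatic exponent}

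A weak solution is called admissible if its total energy never exceeds that of the data. This is the condition behind the weak--strong uniqueness principle. Whether admissible solutions of \eqref{E} exist for arbitrary data is a long--standing question; see Feireisl \cite[Open problem I]{F2} for its counterpart for the complete Euler system. General existence is known in the larger class of dissipative solutions, see Breit, Feireisl, and Hofmanov\'a \cite{BFH}. Chen, Vasseur, and Yu \cite{CVY} constructed admissible weak solutions for a \emph{dense} set of data if $\gamma\le 1+2/d$. Boutros and Markfelder \cite{BM} treat a dense set of data with the local form of the energy inequality.

The monatomic exponent $1+2/d$ enters for the following reason. Averaging solutions with different densities creates an additional pressure $r\ge0$, which is stored as the internal energy $r/(\gamma-1)$. Convex integration reproduces this pressure by oscillations of the momentum, which have kinetic energy $dr/2$. For $\gamma>1+2/d$, the second quantity is the larger one. In fact, a mixture of two solutions of \eqref{E} need not be a limit of weak solutions at all, see Chiodaroli et al.\ \cite{CFKW} and Gallenm\"uller and Wiedemann \cite{GW}.

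Set
\begin{equation}\label{gd}
\gamma_2=\frac{5+\sqrt{13}}{2},\qquad \gamma_3=3 .
\end{equation}
For \emph{any} initial data of finite energy $E_0$, we establish:
\begin{itemize}
\item existence of a global \emph{admissible} weak solution if $1<\gamma<\gamma_d$, see Theorem \ref{T2};
\item existence of global weak solutions with any prescribed smooth non--decreasing energy $\mathcal{E}(t)>E_0$, $t>0$, for all $\gamma>1$, see Theorem \ref{T1}.
\end{itemize}

The closest earlier work is \cite{DW}. There, a subsolution is restarted at a time when it has lost energy, and the original and the restarted subsolution are averaged. This leaves an energy reserve that pays for regularization and convex integration. We also restart and average. The argument of \cite{DW}, however, depends on the convexity of the set of subsolutions below a given energy level, and this fails for \eqref{E} as soon as $\gamma>1+2/d$. Most of the present paper is needed to do without convexity.

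\subsection{General strategy}

Section \ref{P} lists the known results that we use.

In Section \ref{L}, we introduce piecewise smooth subsolutions, called paths. Two states are linked at a given energy level if they are weak limits of the endpoints of paths. We show that oscillations and concentrations at the endpoints can be damped in a vanishing time. As a consequence, links can be composed.

Section \ref{A} is the core of the paper. We prove that a link whose initial state has energy to spare can be lowered to a strictly smaller level, at the price of a small change of its final state, see Proposition \ref{gap}. The hypothesis $\gamma<\gamma_d$ is used only there.

In Section \ref{X}, we assemble infinitely many links and obtain Theorems \ref{T1} and \ref{T2}.

\section{Preliminaries from the theory of the Euler system}\label{P}

\subsection{States, energy}

Let $P(\vr)=p(\vr)/(\gamma-1)$. The function
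\[
\en(\vr,\vm)=\frac{|\vm|^2}{2\vr}+P(\vr),\qquad \vr\ge0,
\]
is convex and lower semicontinuous if $\en(0,0)=0$ and $\en(0,\vm)=\infty$ for $\vm\ne0$. A \emph{state} is a pair $U=[\vr,\vm]$ of functions on $\Q$ with positive mass and finite energy $E(U)=\intO{\en(U)}$. Quotients such as $\vm/\sqrt\vr$ are set to zero on the vacuum. A state is \emph{regular} if it is smooth and $\vr>0$.

We fix $M>0$, $\vc q\in R^d$, and denote by $\St$ the set of states with mean $[M,\vc q]$. The sets $\St\cap\{E\le e\}$ are compact and metrizable in the weak topology of $L^\gamma\times L^{2\gamma/(\gamma+1)}$. We say that $U_n\to U$ \emph{strongly} if $U_n\wto U$ and $E(U_n)\to E(U)$. Convolution with the heat kernel shows that any $U\in\St$ is the strong limit of regular states $U_n\in\St$ with $E(U_n)\le E(U)$. Finally, we write
\[
\dist(U,U')=\|\vr-\vr'\|_{L^\gamma}+\left\|\frac{\vm-\vm'}{\sqrt{M+\vr+\vr'}}\right\|_{L^2}.
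\]

\begin{Lemma}\label{strong}
Let $U_n\to U$ strongly. Then $\vr_n\to\vr$ in $L^\gamma$ and $\vm_n/\sqrt{\vr_n}\to\vm/\sqrt\vr$ in $L^2$. If also $U'_n\to U$ strongly, then $\dist(U_n,U'_k)\to0$ as $n,k\to\infty$.
\end{Lemma}

\begin{proof}
The kinetic and the internal energy are both weakly lower semicontinuous, so each of them converges. This gives the claim for the densities. Any weak $L^2$ limit point $\vc z$ of $\vc z_n=\vm_n/\sqrt{\vr_n}$ satisfies $\vm=\sqrt\vr\,\vc z$, and therefore
$\|\vm/\sqrt\vr\|_{L^2}\le\|\vc z\|_{L^2}\le\lim\|\vc z_n\|_{L^2}=\|\vm/\sqrt\vr\|_{L^2}$.
Thus $\vc z=\vm/\sqrt\vr$ and the convergence is strong. For the last claim, write $\vm_n=\sqrt{\vr_n}\vc z_n$, $\vm_k'=\sqrt{\vr_k'}\vc z_k'$. After division by $(M+\vr_n+\vr_k')^{1/2}$, the factors in front of $\vc z_n$, $\vc z_k'$ are bounded by one and have the same limit in measure.
\end{proof}

\subsection{Weak solutions}

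\begin{Definition}[Admissible weak solution]
A \emph{weak solution} with the initial state $U_0$ is a weakly continuous family of states $U(t)$, $t\ge0$, such that $U(0)=U_0$, the energy $E(U(t))$ is bounded on bounded intervals, and \eqref{E} holds in $\mathcal D'((0,\infty)\times\Q)$. It is \emph{admissible} if $E(U(t))\le E(U_0)$ for all $t\ge0$.
\end{Definition}

By weak continuity, the usual integral identities, with boundary terms, hold between any two times. In particular, weak solutions on adjacent time intervals can be concatenated.

\subsection{Dissipative solutions, convex integration}

Regular states generate smooth solutions with positive density on a short time interval, see Majda \cite{Maj}. For long times, we use the following result of \cite{BFH}.

\begin{Proposition}[Dissipative solutions]\label{diss}
Let $\gamma>1$ and let $U_0$ be a state. There are a weakly continuous family of states $U(t)=[\vr,\vm](t)$, $t\ge0$, with $U(0)=U_0$, positive semidefinite matrix measures $\mathfrak R_v(t)$, and non--negative measures $\mathfrak R_p(t)$, weakly-(*) measurable in $t$, such that
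\[
\partial_t\vr+\Div\vm=0,\qquad
\partial_t\vm+\Div\left(\frac{\vm\otimes\vm}{\vr}+p(\vr)\I+\mathfrak R_v+\mathfrak R_p\I\right)=0
\]
in the sense of distributions, and
\[
E(U(t))+\frac12\tr\mathfrak R_v(t)(\Q)+\frac{1}{\gamma-1}\mathfrak R_p(t)(\Q)\le E(U_0)\quad\mbox{for a.a. } t>0 .
\]
\end{Proposition}

The formulation in \cite{BFH} contains a Young measure. Its oscillation defects can be included in $\mathfrak R_v$, $\mathfrak R_p$ because the functions
\begin{equation}\label{convex}
[\vr,\vm]\mapsto\frac{|\vm\cdot\xi|^2}{\vr},\ \ \xi\in R^d,\qquad\mbox{and}\qquad \vr\mapsto p(\vr)
\end{equation}
are convex, see Feireisl, Luk\'a\v cov\'a--Medvi\v dov\'a, and Mizerov\'a \cite[Section 6]{FLM}.

Convex integration is needed only in the following form.

\begin{Proposition}[Convex integration]\label{ci}
Let $\vr>0$, $\vm$, and a symmetric positive definite matrix field $\RS$ be smooth on $[t_0,t_1]\times\Q$. Then there are infinitely many bounded fields $\vv\in C_{\rm weak}([t_0,t_1];L^2)$ with $\vv(t_0)=\vv(t_1)=0$ such that
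\[
\Div\vv=0,\qquad \partial_t\vv+\Div\left(\frac{(\vm+\vv)\otimes(\vm+\vv)}{\vr}-\frac{\vm\otimes\vm}{\vr}-\RS\right)=0
\]
in the sense of distributions, and $|\vm+\vv|^2/\vr=|\vm|^2/\vr+\tr\RS$ a.e.
\end{Proposition}

This is the existence theorem for the abstract Euler system of Feireisl \cite[Theorem 13.2.1]{F1}, with the fixed coefficients $\vc h=\vm$, $r=\vr$, $2e=|\vm|^2/\vr+\tr\RS$, and $\mathbb H=\frac{2e}{d}\I-\vm\otimes\vm/\vr-\RS$. The zero field is a strict subsolution, since $\frac d2\lambda_{\max}[\vm\otimes\vm/\vr+\mathbb H]=e-\frac d2\lambda_{\min}[\RS]<e$.

Finally, let $\vc f$ be a vector field with zero mean on a flat torus of any dimension. We set
\[
\mathcal R\vc f=\nabla\vc w+\nabla\vc w^T-({\rm div}\,\vc w)\I,\qquad \vc w=\Delta^{-1}\vc f .
\]
Then $\mathcal R\vc f$ is symmetric and ${\rm div}\,\mathcal R\vc f=\vc f$. By the elliptic $L^q$ estimates and compact embedding, $\mathcal R\vc f_k\to0$ uniformly whenever $\vc f_k\to0$ weakly-(*) in $L^\infty$.

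\section{Paths and links}\label{L}

In this section, $\gamma>1$ is arbitrary. The letter $C$ denotes constants depending only on $d$ and $\gamma$.

\subsection{Paths}

\begin{Definition}[Path]
A \emph{path} on a compact time interval is a triple $Z=(\vr,\vm,\F)$, with $\vr>0$ and $\F$ symmetric, that has the following properties. The interval is divided into finitely many pieces. On each piece, $Z$ is smooth up to the endpoints and
\[
\partial_t\vr+\Div\vm=0,\qquad \partial_t\vm+\Div\F=0,\qquad
\RS\equiv\F-\frac{\vm\otimes\vm}{\vr}-p(\vr)\I\ge0 .
\]
The state $Z(t)=[\vr,\vm](t)$ is continuous across the division points. The \emph{cost} of $Z$ is
\begin{equation}\label{cost}
H_Z(t)=E(Z(t))+\frac12\intO{\tr\RS}=\intO{\left[\frac12\tr\F-c\,p(\vr)\right]},\qquad c=\frac d2-\frac1{\gamma-1}.
\end{equation}
\end{Definition}

The cost is the energy that Proposition \ref{ci} would produce. It is comparable to $\intO{\tr\F}$. Note that $c>0$ exactly if $\gamma>1+2/d$.

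Paths can be shifted in time, concatenated, and reversed by passing to $(\vr,-\vm,\F)(-t)$. The mean of $Z(t)$ is constant. For a path in $\St$ and a smooth $\varphi$, the equations give
\begin{equation}\label{lip}
\left|\intO{(Z(t)-Z(s))\cdot\varphi}\right|\le C\,(M+\sup H_Z)\,\|\Grad\varphi\|_{L^\infty}|t-s| .
\end{equation}
The same holds for weak solutions, with the energy in place of the cost.

By \eqref{convex}, averages of paths are paths. More precisely, $Z=(1-\mu)Y+\mu X$, $0\le\mu\le1$, satisfies
\begin{equation}\label{mix1}
\F_Z-\frac{\vm_Z\otimes\vm_Z}{\vr_Z}\ge\pi\I,\qquad \pi\equiv(1-\mu)p(\vr_Y)+\mu p(\vr_X)\ge p(\vr_Z),
\end{equation}
and
\begin{equation}\label{mix2}
H_Z=(1-\mu)H_Y+\mu H_X+c\intO{(\pi-p(\vr_Z))}\le H_Y+C\mu(H_Y+H_X).
\end{equation}
The inequality in \eqref{mix2} follows from $p(\vr_Z)\ge(1-\gamma\mu)p(\vr_Y)$.

\subsection{Construction of paths}

The first lemma rests on repeated restarts. This device is familiar from the selection theory of dissipative solutions, see \cite{BFH,FJL}.

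\begin{Lemma}\label{flow}
Let $B$ be a regular state, $T>0$, and $e>E(B)$. Then there is a path $Z$ on $[0,T]$ with $Z(0)=B$ and $H_Z\le e$.
\end{Lemma}

\begin{proof}
{\bf Step 1:} Let $\kappa=\min\{\frac12,\frac1{d(\gamma-1)}\}$ and $\delta>0$. We first find a path starting from $B$ such that
\begin{equation}\label{kap}
E(Z(t))+\kappa\intO{\tr\RS}\le E(B)+\delta .
\end{equation}
The left--hand side is the integral of
\[
\kappa\,\tr\F+\left(\tfrac12-\kappa\right)\frac{|\vm|^2}{\vr}+\big(1-\kappa d(\gamma-1)\big)P(\vr),
\]
which is linear in $\F$ and convex in $[\vr,\vm]$. Let $[\vr,\vm]$ be the smooth solution starting from $B$ on a short interval $[0,2\tau]$, $\tau<T$, continued by Proposition \ref{diss}. We mollify $\vr$, $\vm$, and the total momentum flux by the heat kernel $e^{\ell\Delta}$ in space and by a smooth average over $(t,t+\ell)$ in time. By Jensen's inequality, the result $(\vr_\ell,\vm_\ell,\F_\ell)$ is a path satisfying \eqref{kap} with $\delta=0$.

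To restore the initial state, take a smooth $\chi(t)$ equal to $1$ near $0$ and to $0$ near $\tau$. On $[0,\tau]$, replace $[\vr_\ell,\vm_\ell]$ by
\[
\tilde\vr=\vr_\ell+\chi(\vr-\vr_\ell),\qquad
\tilde\vm=\vm_\ell+\chi(\vm-\vm_\ell)-\chi'\Grad\Delta^{-1}(\vr-\vr_\ell).
\]
This pair solves the equation of continuity and tends to the smooth solution in $C^\infty$ as $\ell\to0$. Its residual $\vc f$ in the momentum equation of \eqref{E} has zero mean and tends to zero uniformly. Taking $\RS=\|\mathcal R\vc f\|_{L^\infty}\I-\mathcal R\vc f$ on $[0,\tau]$, and $\ell$ small, we get \eqref{kap}.

{\bf Step 2:} We follow this path until $E(Z(t))=E(B)-\delta$ for the first time. Up to then, $\kappa\intO{\tr\RS}\le2\delta$, so that $H_Z\le E(B)+\delta+\delta/\kappa$. We then apply Step 1 to the state reached, and repeat. Each restart lowers the energy by $\delta$, so the time $T$ is reached after finitely many restarts. It remains to take $\delta$ small.
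\end{proof}

At a large but bounded cost, any state with the same mean can be reached.

\begin{Lemma}\label{steer}
Let $B$ be a regular state of mass $M_B$, and $\tau>0$. There is a path of duration $\tau$ from $B$ to the constant state with the same mean, of cost at most $C(E(B)+M_B\tau^{-2})$. Any two regular states $B,B'\in\St$ are joined by a path of duration $\tau$ and cost at most $C(E(B)+E(B')+M\tau^{-2})$.
\end{Lemma}

\begin{proof}
Let $(\vr,\vm,\F)$ be a path starting from $B$ with cost at most $2E(B)$. Its Galilean transforms
\[
(\vr,\ \vm+\vr\vv,\ \F+\vm\otimes\vv+\vv\otimes\vm+\vr\vv\otimes\vv)(t,x-t\vv),\qquad \vv\in R^d,
\]
are paths. Average them with respect to $\tau^d\phi(\tau\vv)\D\vv$, where $\phi(z)=\prod_i(1-|z_i|)^+$. As $\phi$ is even, the average starts from $B$, and $\intO{\tr\F}$ increases by at most $CM_B\tau^{-2}$. The state at time $\tau$ is constant, because
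\[
\sum_{k\in Z^d}\phi(z+k)=1,\qquad \sum_{k\in Z^d}(z+k)\phi(z+k)=0 .
\]
The second claim follows by concatenating such a path with a reversed one.
\end{proof}

Used with a small weight, these paths close small jumps.

\begin{Lemma}\label{jump}
For any $e,\tau,\eta>0$ there is $\delta>0$ with the following property. Let $Z^-$, $Z^+$ be paths in $\St$ on $[-\tau_-,0]$, $[0,\tau_+]$, with $\tau_\pm\ge\tau$, $H_{Z^\pm}\le e$, and $\dist(Z^-(0),Z^+(0))\le\delta$. Then there is a path $Z$ on $[-\tau_-,\tau_+]$ from $Z^-(-\tau_-)$ to $Z^+(\tau_+)$ such that $H_Z\le H_{Z^\pm}+\eta$ on the respective intervals.
\end{Lemma}

\begin{proof}
Let $0<\mu<1$, let $\vr^\pm$ be the densities of $Z^\pm(0)$, and set $[\sigma,\vc w]=\frac{1-\mu}{2\mu}(Z^+(0)-Z^-(0))$. This pair has zero mean. If $\delta$ is small compared with $\mu$, then $\|\sigma\|_{L^\gamma}<M/4$ and $\|\vc w(M+\vr^-+\vr^+)^{-1/2}\|_{L^2}\le1$. Choose $k\in(0,M/4]$ with $\intO{\sqrt{\sigma^2+k^2}}=M/4$, and put
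\[
r=\frac{M+\vr^-+\vr^+}{4}+\sqrt{\sigma^2+k^2},\qquad N^\pm=[r\mp\sigma,\ \vc q\mp\vc w].
\]
The states $N^\pm\in\St$ are regular, their energy is bounded in terms of $e$ and the fixed parameters only, and
\[
(1-\mu)Z^-(0)+\mu N^-=(1-\mu)Z^+(0)+\mu N^+ .
\]
Lemma \ref{steer} provides paths $V^-$ from $Z^-(-\tau_-)$ to $N^-$ and $V^+$ from $N^+$ to $Z^+(\tau_+)$ on the two intervals, with cost bounded independently of $\mu$. By \eqref{mix2}, the path $Z=(1-\mu)Z^\pm+\mu V^\pm$ has the required properties if we fix first $\mu$ and then $\delta$ small.
\end{proof}

\subsection{Damping of oscillations and concentrations}

\begin{Proposition}\label{damp}
Let $B_n\in\St$ be regular, $B_n\wto A$, and $\limsup E(B_n)<e$. Then, along a subsequence, there are paths starting from $B_n$, with cost at most $e$ and durations tending to zero, whose final states converge to $A$ strongly.
\end{Proposition}

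\begin{proof}
{\bf Step 1: Reduction.} Consider all families of paths that start from a subsequence of $B_n$, have cost at most $e$, and have durations (possibly zero) tending to zero. By \eqref{lip}, their final states tend weakly to $A$. Let $e_*$ be the infimum, over these families, of the lower limit of the final energies. Then $E(A)\le e_*<e$, and a diagonal argument gives a family whose final energies tend to $e_*$. We denote its final states again by $B_n=[\vr_n,\vr_n\vu_n]$. We have to show that $e_*=E(A)$.

Suppose that $e_*>E(A)$. We shall construct, along a subsequence, paths $V_n$ on $[0,\tau_n]$ with
\begin{equation}\label{goal}
V_n(0)=B_n,\qquad \tau_n\to0,\qquad \sup_n\sup H_{V_n}<\infty,\qquad \limsup E(V_n(\tau_n))<e_* .
\end{equation}
Let $X_n$ be a path on $[0,\tau_n]$ starting from $B_n$ with cost at most $E(B_n)+1/n$. By \eqref{mix2}, for a small fixed $\mu>0$ and large $n$, the cost of $(1-\mu)X_n+\mu V_n$ is below $e$. By convexity of $E$, the upper limit of its final energy is below $e_*$. This contradicts the definition of $e_*$.

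{\bf Step 2: Splitting.} We separate $B_n$ into a bounded part, a part of small energy, and a part of vanishing mass, as in the biting lemma. Let $\psi$ be smooth and non--increasing, with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. Put $\chi^L_n=\psi((\vr_n+|\vu_n|^2)/L)$. Passing to a subsequence, we have, for every integer $L\ge1$,
\[
\chi_n^LB_n\to A^L=[\vr^L,\vm^L],\qquad \chi^L_n\en(B_n)\to\en^L\qquad\mbox{weakly-(*) in }L^\infty .
\]
The functions $\en^L$ increase to some $\en^\infty\in L^1$, and $\sigma\equiv e_*-\intO{\en^\infty}\ge0$. The energy bound implies that $(1-\chi^L_n)B_n\to0$ in $L^1$ as $L\to\infty$, uniformly in $n$. Hence $A^L\to A=[\vr,\vm]$ in $L^1$, with $\vr^L\nearrow\vr$. By convexity, $\en(A^L)\le\en^L\le\en^\infty$; in particular, $A^L=0$ where $\vr=0$. Dominated convergence yields
\begin{equation}\label{AL}
E(A^L)\to E(A)\le e_*-\sigma\quad\mbox{as }L\to\infty .
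\end{equation}

Choose $L_n\to\infty$ so slowly that $\intO{\chi_n^{L_n}\en(B_n)}\to\intO{\en^\infty}$. For fixed $L$ and large $n$, set
\[
\zeta^1_n=\left(1-\tfrac2n\right)\chi^L_n,\quad
\zeta^2_n=\left(1-\tfrac2n\right)(\chi^{L_n}_n-\chi^L_n)+\tfrac1n,\quad
\zeta^3_n=\left(1-\tfrac2n\right)(1-\chi^{L_n}_n)+\tfrac1n .
\]
These weights add up to one. The states $\zeta^2_nB_n$ and $\zeta^3_nB_n$ are regular, the mass $M_n$ of the latter tends to zero, and
\[
\limsup_{n}E(\zeta^2_nB_n)\le r_L\equiv\intO{(\en^\infty-\en^L)},\qquad \limsup_nE(\zeta^3_nB_n)\le\sigma .
\]
We let the three parts evolve separately as triples $V_n^i$ that solve the two linear equations and satisfy
\begin{equation}\label{Lam}
\F^i\ge\frac{\vm^i\otimes\vm^i}{\vr^i}+\Lambda p(\vr^i)\I,\qquad \Lambda=3^{\gamma-1}.
\end{equation}
Their sum $V_n$ is then a path, because $|\vm\cdot\xi|^2/\vr$ is subadditive and $p(\sum\vr^i)\le\Lambda\sum p(\vr^i)$.

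{\bf Step 3: The bounded part.} Here we use free transport. Let $\phi$ be a smooth even probability density supported in the unit ball, and set
\[
f_n(x,\xi)=(\zeta^1_n\vr_n)(x)\,\phi(\xi-\vu_n(x)),\qquad
V^1_n=\int_{R^d}(1,\xi,\xi\otimes\xi)f_n(x-t\xi,\xi)\D\xi+(0,0,K_L\I).
\]
The functions $f_n$ are bounded and have bounded support in $\xi$, uniformly in $n$. Thus $V_n^1$ and its velocity are uniformly bounded, and \eqref{Lam} holds if the constant $K_L$ is large.

We may assume that $f_n\to f$ weakly-(*), where $\int[1,\xi]f\D\xi=A^L$. For fixed $t>0$, the substitution $y=x-t\xi$ shows that the functions $V^1_n(t)$ are Lipschitz in $x$, uniformly in $n$. They therefore converge uniformly to $\int[1,\xi]f(x-t\xi,\xi)\D\xi$, and this function tends to $A^L$ in $L^1$ as $t\to0$. Consequently, we can choose $\tau_n\to0$ so slowly that
\[
\tau_n^2\ge M_n\quad\mbox{and}\quad V^1_n(\tau_n)\to A^L\ \mbox{in }L^1 .
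\]

{\bf Step 4: The remaining parts.} We apply Lemmas \ref{flow} and \ref{steer} to the pressure law $\Lambda p$. The first gives $V_n^2$, with bounded cost and $\limsup_nE(V^2_n(\tau_n))\le2\Lambda r_L$. The second gives $V^3_n$, with bounded cost, which ends at a constant state $[M_n,\vc q_n]\to0$. By Jensen's inequality, $\limsup|\vc q_n|^2/(2M_n)\le\sigma$. Hence the cost of $V_n$ is bounded uniformly in $n$.

By subadditivity, the kinetic energy density of $(V^1_n+V^3_n)(\tau_n)$ is uniformly bounded. On $\{\vr^L>0\}$, it converges in measure to that of $A^L$. Its integral over $\{\vr^L=0\}$ is at most $\sigma|\{\vr^L=0\}|+o(1)$. We add $V^2_n$, using subadditivity for the kinetic energy and the triangle inequality in $L^\gamma$ for the internal energy, and obtain
\[
\limsup_nE(V_n(\tau_n))\le E(A^L)+\sigma|\{\vr^L=0\}|+\omega_L,\qquad \omega_L\to0\mbox{ as }L\to\infty .
\]
The right--hand side tends to $E(A)+\sigma|\{\vr=0\}|$. This is smaller than $e_*$: by assumption if $\sigma=0$, and by \eqref{AL} and $|\{\vr=0\}|<1$ if $\sigma>0$. Thus \eqref{goal} holds for a sufficiently large fixed $L$.
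\end{proof}

\subsection{Links}

\begin{Definition}[Link]
Let $A,A'\in\St$ and $\tau>0$. We say that $A$ is \emph{linked} to $A'$ in time $\tau$ at the level $e$, and write
\[
A\link{\tau}{e}A',
\]
if there are paths $Z_n$ in $\St$ on $[0,\tau_n]$ such that
\[
\tau_n\to\tau,\qquad \limsup_n\,\sup H_{Z_n}\le e,\qquad Z_n(0)\wto A,\qquad Z_n(\tau_n)\wto A' .
\]
\end{Definition}

\begin{Proposition}\label{links}
\begin{enumerate}
\item[{\rm (i)}] If $A_n\link{\tau_n}{e_n}A_n'$, where $A_n\wto A$, $A_n'\wto A'$, $\tau_n\to\tau>0$, $e_n\to e$, then $A\link{\tau}{e}A'$.
\item[{\rm (ii)}] The paths defining a link can be chosen so that both endpoints converge strongly.
\item[{\rm (iii)}] If $A\link{\tau}{e}A'$ and $A'\link{\tau'}{e}A''$, then $A\link{\tau+\tau'}{e}A''$.
\item[{\rm (iv)}] Let $A\link{\tau}{e}A'$ and $\bar e>0$. There is $K>0$ such that
\[
(1-\mu)A+\mu N\link{\tau}{e+K\mu}A'\quad\mbox{for all }\mu\in[0,1]\mbox{ and all }N\in\St\mbox{ with }E(N)\le\bar e .
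\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Claim (i) follows by a diagonal argument. For (ii), fix $e'>e$. We prolong $Z_n$ by Proposition \ref{damp} with cost at most $e'$, and do the same with the reversed paths. A diagonal argument as $e'\searrow e$ gives the claim. Claim (iii) follows from (ii), Lemma \ref{strong}, and Lemma \ref{jump}. For (iv), let $N_n\to N$ strongly, with $N_n\in\St$ regular and $E(N_n)\le\bar e$. Join $N_n$ to $Z_n(\tau_n)$ in time $\tau_n$ by the path $V_n$ of Lemma \ref{steer}, and apply \eqref{mix2} to $(1-\mu)Z_n+\mu V_n$.
\end{proof}

\section{Averaging beyond the monatomic exponent}\label{A}

If $c>0$, the cost of an average exceeds the average of the costs, see \eqref{mix2}. We first reduce this excess and then compensate for it. We write
\[
g=\gamma-1,\qquad \beta=\frac{dg}{dg+1},\qquad P(y|z)=P(y)-P(z)-P'(z)(y-z).
\]

\subsection{Layers of near vacuum}

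By \eqref{cost}, the cost decreases if the mean pressure grows while the mean of $\F$ is kept. We achieve this by compressing the gas into small cells, separated by almost empty layers that move with the flow. The stress below is modelled on the diagonal divergence--free tensors considered by Serre \cite{Se}, whose $i$-th entry does not depend on the $i$-th variable.

\begin{Lemma}\label{layers}
Let $c>0$. Let $Z=(\vr,\vm,\F)$ be a smooth path in $\St$ on $[t_0,t_1]$, and let $\pi$ be a smooth function such that $\F-\vm\otimes\vm/\vr\ge\pi\I$, $\pi\ge p(\vr)$, and
\[
\intO{\left[\frac12\tr\F-c\,p(\vr)^{1-\beta}\pi^\beta\right]}\le e\quad\mbox{on }[t_0,t_1].
\]
Then $Z(t_0)\link{t_1-t_0}{e}Z(t_1)$.
\end{Lemma}

\begin{proof}
By Proposition \ref{links}(i), it is enough to reach the level $e+(d+1)\eta$ for any $\eta>0$.

{\bf Step 1: The profile.} Let $W=(\pi/p(\vr))^{1/(dg+1)}\ge1$. Given a smooth positive $1$-periodic function $\phi$ with mean one, set
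\[
w(t,x,s)=W\int_0^{1/W}\phi(s-s')\D s' .
\]
Then $w$ is smooth, $0<w\le W$, and $\int_0^1w\D s=1$. As $\phi$ concentrates at the integers, $\int_0^1w^\gamma\D s\to W^g$ uniformly in $(t,x)$. Since $p(\vr)W^{dg}=p(\vr)^{1-\beta}\pi^\beta$, we can fix $\phi$ so that
\begin{equation}\label{prof}
\intO{\left[\frac12\tr\F-c\,p(\vr)\Big(\int_0^1w^\gamma\D s\Big)^d\right]}\le e+\eta\quad\mbox{on }[t_0,t_1].
\end{equation}

{\bf Step 2: The cell tensor.} By Proposition \ref{links}(iii), we may now divide $[t_0,t_1]$ into short intervals and treat each of them, say $[s_0,s_1]$, separately. Put $\vu=\vm/\vr$, and let $\Phi$ solve
\[
\partial_t\Phi_i+\vu\cdot\Grad\Phi_i=0,\qquad \Phi_i(s_0,x)=x_i .
\]
Then $\Phi(t,\cdot)$ is a diffeomorphism of $\Q$. Define $\vc b_i$ by $\vc b_i\cdot\Grad\Phi_j=\delta_{ij}$. For $y\in\Q$, write $w_i=w(t,x,y_i)$, $w^{(i)}=\prod_{j\ne i}w_j$, and set
\[
\tilde\vr=\vr\prod_{i=1}^dw_i,\qquad
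\tilde{\mathbb S}=\F-\vr\vu\otimes\vu+2\eta\I+\pi\sum_{i=1}^d(w^{(i)}-1)\,\vc b_i\otimes\vc b_i .
\]
For each $i$, we have $p(\tilde\vr)\le p(\vr)\,w^{(i)}W^{\gamma+(d-1)g}=\pi w^{(i)}$. If the $\vc b_i$ were the standard basis, this would give $\tilde{\mathbb S}\ge(p(\tilde\vr)+2\eta)\I$. On sufficiently short intervals they are uniformly close to it, and so
\begin{equation}\label{room}
\tilde{\mathbb S}\ge(p(\tilde\vr)+\eta)\I .
\end{equation}
Consider the symmetric space--time tensors
\[
\A=\begin{pmatrix}\vr&\vm^T\\ \vm&\F+2\eta\I\end{pmatrix},\qquad
\tilde\A(t,x,y)=\tilde\vr\,(1,\vu)\otimes(1,\vu)+\begin{pmatrix}0&0\\0&\tilde{\mathbb S}\end{pmatrix}.
\]
We have ${\rm div}_{t,x}\A=0$, and
\begin{equation}\label{cell}
\int_{\Q}\tilde\A\D y=\A,\qquad (\partial_{y_j}\tilde\A)\nabla_{t,x}\Phi_j=0,\quad j=1,\dots,d .
\end{equation}
The second identity holds because $(1,\vu)\cdot\nabla_{t,x}\Phi_j=0$ and $w^{(j)}$ does not depend on $y_j$.

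{\bf Step 3: Fast oscillations.} Extend $\vr$, $\vm$, $\F$, $\pi$ smoothly to a slightly larger time interval, and define $w$, $\Phi$, $\tilde\A$ there in the same way. The identities \eqref{cell} remain valid. Let $\chi(t)$ be a cut--off supported in the larger interval and equal to one on $[s_0,s_1]$. For integers $k$, we view
\[
\vc f_k={\rm div}_{t,x}\Big[\chi(t)\big(\tilde\A(t,x,k\Phi(t,x))-\A(t,x)\big)\Big]
\]
as fields on a $(d+1)$-dimensional torus. By \eqref{cell}, they are uniformly bounded and tend to zero weakly-(*). Hence $\mathcal R\vc f_k\to0$ uniformly, and $\A_k=\tilde\A(t,x,k\Phi)-\mathcal R\vc f_k$ is divergence--free on $[s_0,s_1]\times\Q$.

For any continuous $G(t,x,y)$, the change of variables $x\mapsto\Phi(t,x)$ shows that
\[
\intO{G(t,x,k\Phi)}\to\int_{\Q}\int_{\Q}G\D y\D x\quad\mbox{uniformly in }t .
\]
Thus the first row of $\A_k$ converges weakly to $Z(t)$ at every time. Adding a constant symmetric matrix of size $o(1)$, we arrange that its mean is $[M,\vc q]$. Since $\tilde\vr$ is bounded away from zero and \eqref{room} holds, $\A_k$ defines a path for large $k$. By \eqref{cost} and \eqref{prof}, its cost is at most $e+(d+1)\eta+o(1)$.
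\end{proof}

\subsection{The excess cost of an average}

The remaining excess is dominated by the relative internal energy. It is essential that the constant is smaller than one.

\begin{Lemma}\label{theta}
Let $1+2/d<\gamma<\gamma_d$. There are $\theta,\mu_*\in(0,1)$ such that
\[
c\left(\pi-\bar p^{\,1-\beta}\pi^\beta\right)\le\theta\mu P(y|z),\qquad\mbox{where }\ \pi=(1-\mu)p(y)+\mu p(z),\ \ \bar p=p((1-\mu)y+\mu z),
\]
for all $y,z>0$ and $0<\mu\le\mu_*$.
\end{Lemma}

\begin{proof}
By homogeneity, we may take $y=1$, $a=1$. Put
\[
\varphi_1=gP(z|1)=z^\gamma-\gamma z+g,\qquad \varphi_2=gP(1|z)=gz^\gamma-\gamma z^g+1 .
\]
By Young's inequality,
\[
g\varphi_2-\varphi_1=\gamma z\big((g-1)z^g-gz^{g-1}+1\big)\ge0\ \mbox{ if }g\ge1,\qquad
\varphi_2-g\varphi_1=\gamma\big(1-g+gz-z^g\big)\ge0\ \mbox{ if }g\le1 .
\]
Thus $\varphi_1\le\max\{g,1/g\}\varphi_2$. Moreover, $\bar p\ge1+\gamma\mu(z-1)$, so that $0\le\pi-\bar p\le\mu\varphi_1$.

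Denote the left--hand side of the claim by $\ell$. First, $\ell\le c(\pi-\bar p)\le c\mu\varphi_1$, and $\varphi_1/P(1|z)\to1$ as $z\to\infty$. We have $c<1$, always if $d=2$, and because $g<2$ if $d=3$. The claim therefore holds with $\theta=(1+c)/2$ for all $\mu$ and all $z$ larger than some $z_0$.

For $z\le z_0$, we have $\pi/\bar p\to1$ uniformly as $\mu\to0$. Hence
\[
\ell\le c(1-\beta)\,\pi\log\frac{\pi}{\bar p}\le c(1-\beta)\frac{\pi}{\bar p}\,\mu\varphi_1\le(1+o(1))\,\theta_0\,\mu P(1|z),
\qquad \theta_0=\frac{dg-2}{2(dg+1)}\max\left\{g,\frac1g\right\}.
\]
If $d=3$, then $2/3<g<2$ and $\theta_0<\frac27\cdot2$. If $d=2$, then $g>1$ and $\theta_0=g(g-1)/(2g+1)$, which is less than one precisely for $g<(3+\sqrt{13})/2$.
\end{proof}

\subsection{Lowering the level of a link}

We average a given path $Y$ with a path $X$ of lower cost. By Lemma \ref{theta}, this lowers the level as long as the relative internal energy of the two paths is not much larger than the energy saved by $X$. When it grows too large, we move $X$ towards $Y$ and increase its weight, so that the average does not change. The move resembles nudging in data assimilation \cite{AOT}. Because $\theta<1$, we can wait until the move lowers the energy of $X$ by a definite amount. This bounds the number of moves independently of the regularity of $Y$.

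\begin{Proposition}\label{gap}
Let $1<\gamma<\gamma_d$. Suppose that $A\link{\tau}{e}A'$ and $E(A)<e$. Then for every sufficiently small $\mu>0$ there are $e'<e$ and $N\in\St$, $E(N)\le e$, such that
\[
A\link{\tau}{e'}(1-\mu)A'+\mu N .
\]
\end{Proposition}

\begin{proof}
{\bf Step 1: Parameters.} If $c>0$, take $\theta$, $\mu_*$ from Lemma \ref{theta}; otherwise, let $\theta=\mu_*=1/2$. Let $0<\mu\le\mu_*$, and fix
\[
1<\lambda<\frac1\theta,\qquad \delta_0=\frac{e-E(A)}{2},\qquad \nu=\frac{(\lambda-1)\delta_0}{3}.
\]
For regular states $X$, $Y$, write $D(Y|X)=\intO{P(\vr_Y|\vr_X)}$. We have
\[
P(z+\ep(y-z))=(1-\ep)P(z)+\ep P(y)-\ep P(y|z)+P(z+\ep(y-z)|z).
\]
By homogeneity and uniform continuity of $P'$ on $[0,1]$, the last term is at most $o(\ep)\max\{y,z\}^\gamma$ as $\ep\to0$. The kinetic energy is convex. We can therefore fix $\ep\in(0,1)$ such that
\begin{equation}\label{gain}
E(X+\ep(Y-X))\le(1-\ep)E(X)+\ep E(Y)-\ep\big(D(Y|X)-\nu\big)
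\end{equation}
whenever $E(X),E(Y)\le e+1$. Finally, set
\[
\delta_j=\delta_0+j\ep\nu,\qquad \mu_j=\mu(1-\ep)^{J-j},\quad 0\le j\le J,
\]
where $J$ is an integer with $\delta_J>e+1$.

Let $Y_n$ on $[0,\tau_n]$ be paths defining the given link, with $H_{Y_n}\le e_n$, where $e\le e_n\le e+1$ and $e_n\to e$. Let $A_n\in\St$ be regular, $A_n\to A$ strongly, $E(A_n)\le E(A)$. None of the parameters above depends on $n$.

{\bf Step 2: Construction.} Fix $n$ and write $Y=Y_n$. Stage $j$ begins at a time $s_j<\tau_n$ with a regular state $B_j\in\St$ such that
\begin{equation}\label{ind}
E(B_j)<e_n-\delta_j .
\end{equation}
We start with $s_0=0$, $B_0=A_n$. By Lemma \ref{flow}, there is a path $X_j$ on $[s_j,\tau_n]$ starting from $B_j$ with $H_{X_j}\le e_n-\delta_j$. Let $s_{j+1}$ be the first time in $[s_j,\tau_n)$ at which
\[
D(Y(t)|X_j(t))\ge\lambda\delta_j ;
\]
the case $s_{j+1}=s_j$ is allowed. If there is no such time, we set $s_{j+1}=\tau_n$ and stop. Otherwise, we put $B_{j+1}=(X_j+\ep(Y-X_j))(s_{j+1})$. By \eqref{gain},
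\[
E(B_{j+1})\le e_n-\delta_j-\ep\big((\lambda-1)\delta_j-\nu\big)\le e_n-\delta_j-2\ep\nu<e_n-\delta_{j+1}.
\]
So \eqref{ind} holds for $j+1$. As the energy is non--negative, the construction stops at a stage $j<J$.

Define
\[
Z=(1-\mu_j)Y+\mu_jX_j\quad\mbox{on }[s_j,s_{j+1}].
\]
Since $\mu_{j+1}(B_{j+1}-Y)=\mu_j(X_j-Y)$ at the time $s_{j+1}$, the state $Z(t)$ is continuous, and $Z$ is a path on $[0,\tau_n]$.

{\bf Step 3: The level.} On a stage of positive duration, $D(Y|X_j)\le\lambda\delta_j$. Suppose that $c>0$, and let $\pi$ be as in \eqref{mix1}. By \eqref{cost} and Lemma \ref{theta},
\begin{align*}
\intO{\left[\frac12\tr\F_Z-c\,p(\vr_Z)^{1-\beta}\pi^\beta\right]}
&=(1-\mu_j)H_Y+\mu_jH_{X_j}+c\intO{\left[\pi-p(\vr_Z)^{1-\beta}\pi^\beta\right]}\\
&\le e_n-\mu_j\delta_j+\theta\lambda\mu_j\delta_j\le e_n-\alpha,
\end{align*}
where $\alpha=(1-\theta\lambda)\mu_0\delta_0>0$. Lemma \ref{layers}, applied on each smooth piece, and Proposition \ref{links}(iii) give
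\begin{equation}\label{low}
Z(0)\link{\tau_n}{e_n-\alpha}Z(\tau_n).
\end{equation}
If $c\le0$, then \eqref{low} is immediate, as $H_Z\le e_n-\mu_j\delta_j$ by \eqref{mix2}.

It remains to let $n\to\infty$. We have $Z(0)=(1-\mu_0)Y_n(0)+\mu_0A_n\wto A$. Since $\mu_j\le\mu$, we can write $Z(\tau_n)=(1-\mu)Y_n(\tau_n)+\mu N_n$, where $N_n$ is a convex combination of $Y_n(\tau_n)$ and $X_j(\tau_n)$. Along a subsequence, $N_n\wto N$ with $E(N)\le e$. Proposition \ref{links}(i) yields the claim with $e'=e-\alpha$.
\end{proof}

\section{Global weak solutions to the isentropic Euler system}\label{X}

The existence proof has three parts.
\begin{enumerate}
\item {\bf Realization.} A chain of links accumulating at a state gives weak solutions starting from that state, provided the levels lie strictly below the desired energy.
\item {\bf Limit of paths.} Paths of almost minimal cost have a weak limit. It is a weak solution as long as it loses no energy.
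\item {\bf Continuation.} Once energy is lost, Proposition \ref{gap} provides a chain below the initial energy.
\end{enumerate}

\subsection{Realization of chains}

\begin{Proposition}\label{chain}
Let $\gamma>1$. Suppose that $A_k\in\St$, $A_k\wto A$, and
\[
A_{k+1}\link{\tau_k}{e_k}A_k,\quad k=1,2,\dots,\qquad \sum_k\tau_k<\infty .
\]
Let $\mathcal E$ be a smooth non--decreasing function on $(0,\infty)$ with $e_k<\mathcal E(t)$ for all $k$ and all $t>0$. Then there are infinitely many weak solutions $U$ with $U(0)=A$ and $E(U(t))\le\mathcal E(t)$ for all $t>0$, with equality for a.a.\ $t$.
\end{Proposition}

\begin{proof}
Put $3\eta_k=\mathcal E(\tau_{k+1}/2)-e_k>0$. Represent the $k$-th link as in Proposition \ref{links}(ii), and select one path $Z_k$ from the sequence. We require that its duration lies in $[\tau_k/2,2\tau_k]$, that $H_{Z_k}\le e_k+\eta_k$, and that its initial state is within $1/k$ of $A_{k+1}$ in a fixed metric for the weak topology.

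We join the second half of $Z_{k+1}$ to the first half of $Z_k$ by Lemma \ref{jump}, with $\eta=\min\{\eta_k,\eta_{k+1}\}$. The threshold $\delta$ of that lemma does not depend on the selected paths. By Lemma \ref{strong}, it is met if both paths are taken far enough along their sequences. Each $Z_k$ is subject to two such conditions, so all of them can be satisfied.

We obtain a triple $Z$ on an interval $(0,T]$ that is a path on every compact subinterval. On the part coming from $Z_k$, we have $t\ge\tau_{k+1}/2$, and hence
\[
H_Z(t)\le e_k+2\eta_k<\mathcal E(t).
\]
The midpoint states of the $Z_k$ have not been changed, so $Z(t)\wto A$ as $t\to0$ by \eqref{lip}. Using Lemma \ref{flow} on successive unit intervals, we continue $Z$ to $(0,\infty)$ with $H_Z<\mathcal E$.

Now add $\frac2d(\mathcal E-H_Z)\I$ to $\F$. The equations are not affected, $\RS$ becomes positive definite, and the cost becomes $\mathcal E$. On each smooth piece, Proposition \ref{ci} gives infinitely many solutions $U=[\vr,\vm+\vv]$ of \eqref{E}. They have the energy $\mathcal E(t)$ for a.a.\ $t$ and agree with $Z$ at the endpoints of the piece. Their concatenation solves \eqref{E} on $(0,\infty)$. The endpoints accumulate at zero, so $U(t)\wto A$ as $t\to0$ by \eqref{lip}. The energy bound at every time follows by weak lower semicontinuity.
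\end{proof}

\subsection{Limit of paths}

Let $U_0$ be a state with energy $E_0$, and let $\St$ be determined by its mean. By Lemma \ref{flow}, there are paths $Y_n$ in $\St$ on $[0,n]$ such that $Y_n(0)\to U_0$ strongly and $H_{Y_n}\le E_0+1/n$. By \eqref{lip} and the Arzel\`a--Ascoli theorem, a subsequence satisfies $Y_n(t)\wto\overline U(t)$ for all $t\ge0$. The limit is weakly continuous, $\overline U(0)=U_0$, $E(\overline U(t))\le E_0$, and
\begin{equation}\label{Ulink}
\overline U(s)\link{t-s}{E_0}\overline U(t)\quad\mbox{for all }0\le s<t .
\end{equation}
Proposition \ref{chain}, applied to $A_k=\overline U(2^{-k})$, gives our first result.

\begin{Theorem}\label{T1}
Let $d=2,3$ and $\gamma>1$. Let $U_0$ be a state, and let $\mathcal E$ be a smooth non--decreasing function on $(0,\infty)$ with $\mathcal E(t)>E(U_0)$ for all $t>0$.

Then \eqref{E} has infinitely many weak solutions with the initial state $U_0$ such that $E(U(t))\le\mathcal E(t)$ for all $t>0$, with equality for a.a.\ $t$.
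\end{Theorem}

\begin{Remark}
The excess $\mathcal E(t)-E(U_0)$ may vanish arbitrarily fast as $t\to0$. There is then no initial energy jump, and the data are attained strongly.
\end{Remark}

\subsection{Admissible solutions}

Now let $1<\gamma<\gamma_d$, and set
\[
T_*=\inf\{t\ge0\ |\ E(\overline U(t))<E_0\}\in[0,\infty].
\]
For $t<T_*$, we have
\[
E_0=E(\overline U(t))\le\liminf E(Y_n(t))\le\limsup H_{Y_n}(t)\le E_0 .
\]
Thus $Y_n(t)\to\overline U(t)$ strongly, and the stress $\RS$ of $Y_n$ at time $t$ tends to zero in $L^1$. By Lemma \ref{strong} and bounded convergence in time, $\overline U$ solves \eqref{E} on $(0,T_*)$, with energy $E_0$. If $T_*=\infty$, we are done. Otherwise, we need a weak solution starting from $\overline U(T_*)$ with energy at most $E_0$. There are two cases.

If $E(\overline U(T_*))<E_0$, Theorem \ref{T1} with $\mathcal E\equiv E_0$ provides such a solution.

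If $E(\overline U(T_*))=E_0$, there is a strictly decreasing sequence $t_k\to T_*$ with $E(\overline U(t_k))<E_0$. Put $\tau_k=t_k-t_{k+1}$. By \eqref{Ulink} and Proposition \ref{gap}, for any sufficiently small $\mu_k>0$ there are $e_k'<E_0$ and $N_k\in\St$, $E(N_k)\le E_0$, such that
\[
\overline U(t_{k+1})\link{\tau_k}{e_k'}A_k\equiv(1-\mu_k)\overline U(t_k)+\mu_kN_k .
\]
We choose the weights $\mu_k\le1/k$ inductively. Once the $k$-th link is fixed, let $K_k$ be its constant from Proposition \ref{links}(iv), with $\bar e=E_0$. We take $\mu_{k+1}$ so small that $e_k\equiv e_k'+K_k\mu_{k+1}<E_0$. Then
\[
A_{k+1}\link{\tau_k}{e_k}A_k,\qquad A_k\wto\overline U(T_*),
\]
and Proposition \ref{chain} applies with $\mathcal E\equiv E_0$.

In both cases, we concatenate the new solution with $\overline U$ at the time $T_*$. Data of zero mass generate the zero solution. We have proved the main result of the paper.

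\begin{Theorem}\label{T2}
Let
\[
d=3,\ \ 1<\gamma<3,\qquad\mbox{or}\qquad d=2,\ \ 1<\gamma<\frac{5+\sqrt{13}}{2}.
\]
Let the initial data satisfy
\[
\vr_0\ge0,\qquad E_0=\intO{\left[\frac12\frac{|\vm_0|^2}{\vr_0}+P(\vr_0)\right]}<\infty .
\]

Then the Euler system \eqref{E} has an admissible weak solution
\[
\vr\in C_{\rm weak}([0,\infty);L^\gamma(\Q)),\qquad \vm\in C_{\rm weak}([0,\infty);L^{\frac{2\gamma}{\gamma+1}}(\Q;R^d))
\]
with these data. More precisely,
\[
\intO{\left[\frac12\frac{|\vm|^2}{\vr}+P(\vr)\right](t,\cdot)}\le E_0\quad\mbox{for all }t\ge0,
\]
with equality for a.a.\ $t>0$.
\end{Theorem}

\section{Concluding remarks}

The proof of Theorem \ref{T2} yields an alternative. Either the paths $Y_n$ converge strongly at every time to a weak solution, or the data admit infinitely many admissible weak solutions. Convex integration is used only after the time $T_*$. By weak--strong uniqueness, this time cannot precede the breakdown of a classical solution with positive density.

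Admissibility refers to the total energy, as in \cite{CVY,DW}. We do not claim the local energy inequality, whose flux is not controlled by the energy. We also do not exclude that the energy falls below $E_0$ on a null set of times.

We have not settled the existence of admissible solutions for $\gamma\ge\gamma_d$; in that range, we only have Theorem \ref{T1}. The restriction comes from Lemma \ref{theta} alone. For $d=3$, the estimate fails where the density of $Y$ is much smaller than that of $X$. For $d=2$, it fails where the density of $X$ is much smaller than that of $Y$. We do not know whether either threshold reflects a property of the equations.

\end{document}
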